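\documentclass[11pt,leqno]{amsart}

\usepackage{amssymb}
\newtheorem{thm}{\bf Theorem}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{\bf Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Commutators of finite order]{Commutators of finite order in profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be a multilinear commutator word and $G$ a profinite group in which every $w$-value has finite order. We prove that any finitely many $w$-values generate a finite subgroup, and that the closed subgroup $w(G)$ is locally finite provided $w(P)$ is periodic for each Sylow subgroup $P$. The main tool is a positive solution of Wilson's problem on $p$-length and laws of Sylow subgroups. For arbitrary words both conclusions are shown to be false.
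\end{abstract}

\maketitle

\section{Introduction}

A multilinear commutator word is a word built by nesting commutators in such a way that no variable is used twice. Examples are $[x_1,x_2]$, the lower central words $\gamma_k=[x_1,\dots,x_k]$, and the derived words $\delta_k$, where $\delta_0=x_1$ and $\delta_{k+1}$ is the commutator of two copies of $\delta_k$ in disjoint variables. If $w$ is a word and $G$ a profinite group, $w(G)$ stands for the closed subgroup generated by the $w$-values. Subgroups of profinite groups are assumed to be closed unless they are called abstract.

By the theorem of Wilson \cite{wil} and Zelmanov \cite{z92}, a periodic profinite group is locally finite. One would like to draw a similar conclusion about $w(G)$ knowing only that the $w$-values have finite order. Detomi, Morigi and Shumyatsky \cite{dms1} proved that $G'$ is locally finite under the stronger assumption that commutators can generate only periodic pronilpotent subgroups. Khukhro and Shumyatsky \cite{ks1} extended this to all multilinear commutator words. A variant in \cite{dms3} requires that $w$-values have finite order and that, for each Sylow subgroup $P$, the elements of $P$ conjugate in $G$ to $w$-values of $P$ generate a periodic subgroup. With no periodicity assumption on subgroups, the conclusion is known for virtually soluble groups \cite{dms2} and for some finitely generated groups \cite{s01}. The general question is posed in \cite{dms2} for multilinear commutator words, and appears in \cite{ks1} as a conjecture for arbitrary words.

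Our main result is the following.

\begin{thm}\label{main}
Let $w$ be a multilinear commutator word and $G$ a profinite group in which every $w$-value has finite order.
\begin{enumerate}
\item The abstract subgroup generated by the $w$-values is locally finite.
\item If $w(P)$ is periodic for every Sylow subgroup $P$ of $G$, then $w(G)$ is locally finite.
\end{enumerate}
\end{thm}

Part (1) needs no hypothesis on subgroups at all. Part (2) contains the results of \cite{dms1,ks1,dms3} just described, and reduces the question of \cite{dms2} to pro-$p$ groups. We do not settle that remaining case: for an arbitrary pro-$p$ group we obtain local finiteness of the abstract verbal subgroup, but not of its closure. For finitely generated groups and lower central words this distinction disappears.

\begin{cor}\label{coro}
\emph{(a)} If all $\gamma_k$-values in a finitely generated profinite group $G$ have finite order, then $\gamma_k(G)$ is locally finite.

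\emph{(b)} If $w$ is a multilinear commutator word and a residually finite group satisfies a law $w^e=1$ with $e\ge1$, then its $w$-values generate a locally finite subgroup.
\end{cor}

Peng and Yang have recently shown that periodic profinite groups have finite exponent \cite{py}. Their theorem, which we do not use, adds that the closed verbal subgroups in Theorem \ref{main}(2) and Corollary \ref{coro}(a) have finite exponent.

Some restriction on the word is necessary. Example \ref{example} gives a word $w$ and a virtually abelian profinite group $G$ in which every pronilpotent subgroup generated by $w$-values has order at most $2$, while $w(G)$ is not periodic. This disproves the conjecture in \cite{ks1} and answers Problem 15.104 of \cite{kour} in the negative.

In \cite{dms1,ks1} the periodicity of subgroups is used to bound $p$-length. We replace it by a theorem on finite groups which is valid for every word.

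\begin{thm}\label{sylow}
Let $p$ be a prime and $u=u(x_1,\dots,x_d)$ a non-trivial word. There is a number $f$, depending only on $p$ and $u$, with the following property. Let $K$ be a normal subgroup and $P$ a Sylow $p$-subgroup of a finite group $G$. Suppose that for some $t_1,\dots,t_d\in P$ we have
\[u(t_1h_1,\dots,t_dh_d)=1\quad\text{for all }h_1,\dots,h_d\in P\cap K.\]
Then $K$ has a characteristic series of length at most $f$ in which each factor is a $p$-group, a $p'$-group, or a direct product of non-abelian simple groups.
\end{thm}

For $K=G$ this says that any non-trivial law of a Sylow $p$-subgroup bounds the $p$-length of a $p$-soluble group, which solves Wilson's Problem 9.68 in \cite{kour}. It also bounds the non-$p$-soluble length, as conjectured in \cite{ks2}. Special laws were treated by Hall and Higman \cite{hh} and in \cite{wil,ks1,ks2}. Fumagalli, Leinen and Puglisi \cite{flp1} proved the conjecture of \cite{ks2} for $p=2$. In the preprint \cite{flp2} they bound the Fitting height of a soluble group in terms of a law of the whole group. With known reductions such a bound also yields Corollary \ref{coro}(b), so we claim no priority for that statement. For $w=[x_1,x_2]$ it is Problem 17.126 in \cite{kour}, and for prime powers $e$ it is due to Shumyatsky \cite{s99,s00}. Our proofs depend on the classification of finite simple groups.

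\section{Preliminary lemmas}

Fix a prime $p$. We call a finite or profinite group semisimple if it is a Cartesian product of non-abelian finite simple groups. For a finite group $G$, let $\rho(G)$ be the smallest normal subgroup of $O^{p'}(O^p(G))$ with semisimple quotient, and let $\ell(G)$ be the least $i$ such that $\rho^i(G)=1$. To prove Theorem \ref{sylow} we have to bound $\ell(K)$.

The classes of $p$-groups, $p'$-groups and semisimple groups are closed under normal subgroups, quotients and subdirect products. Hence $\rho$ commutes with epimorphisms and $\rho(N)\le\rho(G)$ for $N\trianglelefteq G$. It follows that
\[\max\{\ell(N),\ell(G/N)\}\le\ell(G)\le\ell(N)+\ell(G/N),\]
and that a subdirect product of groups with $\ell\le i$ again has $\ell\le i$. Nilpotent groups, semisimple groups and $p'$-groups have $\ell\le1$, so the generalized Fitting subgroup satisfies $\ell(F^*(G))\le2$. If $V$ is a faithful finite-dimensional $G$-module over a field and $K\trianglelefteq G$, then
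\begin{equation}\label{factors}
\ell(K)\le1+\max_W\ell(K/C_K(W)),
\end{equation}
where $W$ runs over the composition factors of $V$. Indeed, the subgroup acting trivially on all of them is nilpotent. All actions are on the right.

\begin{lem}\label{inner}
Suppose that a subgroup $C$ of a finite group $G$ normalizes every component of $G$ and induces inner automorphisms on $F(G)$. Then $C^{(3)}\le F^*(G)$.
\end{lem}
\begin{proof}
By the classification, the outer automorphism group of a quasisimple group has derived length at most $3$. So $C^{(3)}$ induces inner automorphisms on $F^*(G)$, and $F^*(G)$ contains its centralizer.
\end{proof}

\begin{lem}\label{LC}
Let $K$ be a finite group, $L$ the preimage in $K$ of the subgroup $F^*(K/O_{p'}(K))$, and $U$ a Sylow $p$-subgroup of $L$. Then $\ell(LC_K(U))\le6$.
\end{lem}
\begin{proof}
Put $\ol K=K/O_{p'}(K)$. Since $O_{p'}(\ol K)=1$, we have $F(\ol K)\le\ol U$, and for each component $S$ of $\ol K$ the order of $S/Z(S)$ is divisible by $p$. Thus $\ol U\cap S\not\le Z(S)$, and the image of $C_K(U)$ normalizes $S$. By Lemma \ref{inner}, $LC_K(U)/L$ has derived length at most $3$. Finally, $\ell(L)\le3$.
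\end{proof}

The next lemma collects standard consequences of Clifford's theorem.

\begin{lem}\label{prim}
Let $H\le GL(V)$ be a finite primitive irreducible group over an algebraically closed field. Write $Z=Z(H)$, $F=F(H)$, $E=F/Z$, and let $X$ be the set of components of $H$.
\begin{enumerate}
\item $E$ is the direct product of elementary abelian $r$-groups $E_r$, for primes $r$ different from the characteristic. The commutator map $E\times E\to Z$ is non-degenerate.
\item $V=T_0\otimes\bigotimes_{x\in X}T_x$, where $\dim T_x\ge2$ for $x\in X$, and the component $x$ acts irreducibly on $T_x$ and trivially on the other factors.
\item The subgroup $M$ of elements that centralize $E$ and normalize every component satisfies $\ell(M)\le5$.
\end{enumerate}
\end{lem}
\begin{proof}
Every normal subgroup acts homogeneously. This gives (2), and shows that abelian normal subgroups are scalar and that $|F|$ is prime to the characteristic. In particular $Z(F)=Z$. If $F$ had class $c\ge3$, then $\gamma_{c-1}(F)$ would be abelian and non-central. If the exponent $e$ of $E$ were divisible by $r^2$ for a prime $r$, the preimage of $E^{e/r}$ would be abelian and non-central. This proves (1). By non-degeneracy, every automorphism of $F$ that is trivial on $Z$ and on $E$ is inner. So (3) follows from Lemma \ref{inner}.
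\end{proof}

We need two further results. By a theorem of Larsen and Pink \cite[Theorem 0.2]{lp}, a finite linear group of degree $m$ has a normal subgroup of $m$-bounded index that is nilpotent-by-abelian-by-semisimple. In particular its length $\ell$ is $m$-bounded. By a theorem of Jordan \cite[Section 3.3]{dm}, a finite primitive permutation group with a non-identity element moving at most $m$ points either has $m$-bounded degree or contains the alternating group.

\begin{lem}\label{support}
For every $s\ge1$ there is a number $c_1(s)$ with the following property. If a finite linear group $G\le GL(V)$, over any field, is generated by elements $h$ with $\dim V(h-1)\le s$, then $\ell(G)\le c_1(s)$.
\end{lem}
\begin{proof}
By (\ref{factors}) we may assume that the field is algebraically closed and $V$ is irreducible. Write $V=\bigoplus_{\omega\in\Omega}V_\omega$, where $G$ permutes the summands transitively and each stabilizer is primitive on its summand. Put $m=\dim V_\omega$. If one of the given generators moves $j$ summands, then $jm\le2s$.

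Suppose first that $m>4s^2$. Then no generator moves a summand, so $G$ is primitive, and we use the notation of Lemma \ref{prim}. It is enough to show that each generator $h$ lies in $M$. For any $g\in G$ the element $y=[g,h]$ is a product of a conjugate of $h^{-1}$ and $h$, so $\dim V(y-1)\le2s$.

If $h$ does not centralize $E$, choose $g\in F$ with $y\notin Z$. Then $y$ is conjugate to $\zeta y$ for a scalar $\zeta\neq1$. Hence $\dim\ker(y-1)\le m/2$ and $m\le4s$, a contradiction. If $h$ moves a component $x$, choose a non-scalar element $g$ of $x$ and a vector $t\in T_x$ that is not an eigenvector of $g$. Then $y=g^{-1}g^h$, where $g^h$ acts trivially on $T_x$. Therefore $y-1$ is injective on the tensor product of $t$ with all the other factors. This subspace has dimension $m/\dim T_x\ge\sqrt m$, because the component $x^h$ has the same degree as $x$. So $m\le4s^2$, again a contradiction.

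Now let $m\le4s^2$. The kernel of the action on $\Omega$ is a subdirect product of linear groups of degree $m$, so its length is bounded. If $|\Omega|>1$, let $\Delta$ be a maximal proper block of $\Omega$. Some generator moves $\Delta$, whence $|\Delta|\le s$. Jordan's theorem bounds the length of the primitive group induced on the translates of $\Delta$. In the group induced on $\Omega$, the kernel of this action is a subdirect product of groups of order at most $s!$. The lemma follows.
\end{proof}

Let $\Gamma$ be the free group on $x_1,\dots,x_d$ and $I$ the augmentation ideal of $\F_p\Gamma$. It is well known that $\bigcap_mI^m=0$. For $a\ne0$ let $\deg a$ be the largest $m\ge 0$ with $a\in I^m$. The Fox derivatives are the linear maps $D_1,\dots,D_d$ on $\F_p\Gamma$ determined by
\[D_s(x_j)=\begin{cases}1&\text{if }j=s,\\0&\text{otherwise,}\end{cases}\qquad D_s(zz')=D_s(z)z'+D_s(z')\quad(z,z'\in\Gamma).\]
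If $a\in I$, then $a=\sum_s(x_s-1)D_sa$. Thus, when $\deg a\ge1$, some $D_sa$ is non-zero and has smaller degree than $a$. For a $d$-tuple $g$ of elements of a group $G$, we write $a(g)$ for the image of $a$ in $\F_pG$ under $x_s\mapsto g_s$.

We finish with the known facts on multilinear commutator words and profinite groups that will be used. If $w$ is a multilinear commutator word in $k$ variables, then every $\delta_k$-value is a $w$-value \cite[Lemma 4.1]{s00}.

\begin{thm}\label{known}
Let $w$ be a multilinear commutator word and $G$ a group in which all $w$-values have finite order.
\begin{enumerate}
\item If $G$ is an abstract soluble group, then the $w$-values generate a locally finite subgroup \cite[Lemma 4.2]{s00}.
\item If $G$ is profinite and virtually soluble, then $w(G)$ has finite exponent \cite[Theorem 3]{dms2}.
\end{enumerate}
\end{thm}

Part (1) of the next lemma is a case of \cite[Lemma 4]{dms2}. Part (2) is the argument behind \cite[Lemma 2.2]{as}.

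\begin{lem}\label{cosets}
Let $w=w(x_1,\dots,x_n)$ be a multilinear commutator word, $H$ a normal subgroup of an abstract group $G$, and $1\le s\le n$.
\begin{enumerate}
\item If $w$ vanishes on all tuples whose $s$th entry is in $H$, then $w(g_1,\dots,g_n)$ does not change when $g_s$ is multiplied by an element of $H$.
\item Suppose that $w$ vanishes on $C_1\times\dots\times C_n$, where each $C_i\subseteq G$ is invariant under conjugation by $H$ and $C_s$ is a coset of $H$. Then $w$ still vanishes when $C_s$ is replaced by $H$.
\end{enumerate}
\end{lem}
\begin{proof}[Proof of \emph{(2)}]
We have $[ab,c]=[a,c]^b[b,c]$ and $[c,ab]=[c,a]^{b[b,c]}[c,b]$. Induction on $n$ therefore gives, for $h\in H$,
\[w(g_1,\dots,g_sh,\dots,g_n)=w(y_1,\dots,y_n)\,w(g_1,\dots,h,\dots,g_n),\]
where each $y_i$ is conjugate to $g_i$ under $H$. The assertion follows.
\end{proof}

A profinite group satisfies a coset law if some non-trivial word vanishes on a product of cosets of an open subgroup. A prosoluble group $G$ is an inverse limit of finite soluble groups, and $ph(G)$ is the least length of a normal series of $G$ with pronilpotent factors, or $\infty$ if there is none. We will use the following profinite form of a theorem of Thompson \cite{th}; see \cite[Proposition 7]{dms1}.

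\begin{prop}\label{thompson}
Let a finite soluble group $A$ act continuously and coprimely on a prosoluble group $G$. If $ph(G)=\infty$, then $ph(C_G(A))=\infty$.
\end{prop}

\section{Laws in Sylow subgroups}

We regard a law as an element of $\F_p\Gamma$ that annihilates a module, and argue by induction on its degree. We first move such a relation from an irreducible module to a permutation module. On a permutation module the relation can be differentiated. Let $\F$ be the algebraic closure of $\F_p$. Recall that if $P$ is a finite $p$-group, then every element of $\F P$ with non-zero augmentation is invertible.

\begin{lem}\label{short}
Let $H\le GL(V)$ be a finite primitive irreducible group over $\F$, with the notation of Lemma \ref{prim}, and let $n\ge1$. Let $N$ be the normal subgroup generated by all $h\in H$ such that $\dim[E_r,h]\le4n^4$ for every $r$. Suppose that $P$ is a $p$-subgroup of $H$ and that $\alpha=\sum_{i=1}^na_ih_i\in\F P$ annihilates $V$. Then $\alpha$ annihilates the permutation modules $\F[H/N]$ and $\F X$.
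\end{lem}
\begin{proof}
Let $\sigma_i$ be the automorphism $b\mapsto h_ibh_i^{-1}$ of $F$ and of $E$. Enumerate the pairs $\tau=(i,j)$ with $i<j$ and $h_iN\ne h_jN$. We will choose elements $b_\tau\in F$ one after another so that
\begin{itemize}
\item[(a)] all the elements $\sigma_l(b_\tau)$ commute with each other;
\item[(b)] the image in $E$ of $d_\tau=\sigma_i(b_\tau)\sigma_j(b_\tau)^{-1}$ has prime order and lies outside the subgroup $J_\tau$ generated by the images of the $\sigma_l(b_{\tau'})$ with $\tau'$ preceding $\tau$.
\end{itemize}
Since $h_i^{-1}h_j\notin N$, there is a prime $r$ such that $\sigma_i-\sigma_j$ has rank greater than $4n^4$ on the symplectic $\F_r$-space $E_r$. As $\dim(J_\tau\cap E_r)\le n^3$, there is a subspace $T\le E_r$ with $\dim T>3n^4$ such that $(\sigma_i-\sigma_j)(b)\notin J_\tau$ for all non-zero $b\in T$. For $b\in T$, condition (a) amounts to at most $n^4$ linear and at most $n^2$ quadratic homogeneous equations over $\F_r$. The sum of their degrees is less than $\dim T$, so Chevalley's theorem provides a non-zero solution. Let $b_\tau$ be a preimage of it in $F$.

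Let $A$ be the abelian group generated by $Z$ and all $\sigma_l(b_\tau)$, and let $\lambda_0$ be a character of $A$ occurring in $V$. By (b), the images of the $d_\tau$ in $A/Z$ are independent elements of prime order. Hence there is a character $\mu$ of $A/Z$ such that $\lambda=\lambda_0\mu$ satisfies $\lambda(d_\tau)\ne1$ for all $\tau$. By non-degeneracy $\lambda$ is conjugate to $\lambda_0$ under $F$, so $A$ has an eigenvector $v\ne0$ with character $\lambda$. Now
\[(vh_i)b_\tau=\lambda(\sigma_i(b_\tau))\,vh_i .\]
Thus each $vh_i$ is a common eigenvector of the $b_\tau$. Partition the indices $i$ into classes according to the system of eigenvalues. Since $v\alpha=0$, for each class $C$ we have $v\sum_{i\in C}a_ih_i=0$. So $\sum_{i\in C}a_ih_i$ is not invertible in $\F P$, that is, $\sum_{i\in C}a_i=0$. By the choice of $\lambda$, the elements $h_i$ with $i\in C$ lie in a single coset of $N$. Hence $\alpha$ maps to zero in $\F[H/N]$.

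We turn to $\F X$. For a subspace $L\le T_x$ let $\widehat L\le V$ be the tensor product of $L$ with all the other factors. These are exactly the subspaces of $V$ invariant under the centralizer of the component $x$ in $\mathrm{End}(V)$, so $H$ permutes them compatibly with its action on $X$. The stabilizer $P_x$ acts on them through a $p$-subgroup of $PGL(T_x)$, and therefore fixes a line $L_x$ and a plane $L'_x\supset L_x$. Make this choice for one $x$ in each $P$-orbit and transport it along the orbit. Put
\[V_0=\bigcap_{y\in X}\widehat{L_y},\qquad V_x=\widehat{L'_x}\cap\bigcap_{y\ne x}\widehat{L_y}.\]
Then $V_0$ is $P$-invariant, and the spaces $V_x/V_0$ are non-zero, have direct sum in $V/V_0$, and are permuted by $P$ as the points of $X$ are. Each contains a non-zero $P_x$-fixed vector. Choosing these vectors equivariantly embeds the $P$-module $\F X$ in $V/V_0$. So $\alpha$ annihilates $\F X$.
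\end{proof}

\begin{prop}\label{toperm}
For every $n$ there is a number $c_2(n)$ with the following property. Let $V$ be a faithful irreducible $\F G$-module for a finite group $G$. Then there is a finite $G$-set $Y$ such that
\begin{enumerate}
\item the kernel $G_0$ of the action on $Y$ satisfies $\ell(G_0)\le c_2(n)$;
\item if $P\le G$ is a $p$-subgroup and $\alpha\in\F P$ has at most $n$ terms and annihilates $V$, then $\alpha$ annihilates $\F Y$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $V=\bigoplus_{\omega\in\Omega}V_\omega$, where $G$ is transitive on $\Omega$ and each stabilizer $G_\omega$ induces a primitive group on $V_\omega$. Fix one $\omega$, call this primitive group $H$, and take $X$ and $N$ as in Lemma \ref{short}. Let $Y$ be the $G$-set induced from the $G_\omega$-set $X\sqcup H/N$. It is a disjoint union of non-empty sets $Y_\omega$, permuted by $G$ in the same way as the $V_\omega$.

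Let $R$ be the kernel of $H$ on $X\sqcup H/N$. Then $R\cap C_H(E)$ is the group $M$ of Lemma \ref{prim}, and $R/M$ is isomorphic to a normal subgroup of $N/C_H(E)$. Lemma \ref{support}, applied to each $E_r$, gives $\ell(R)\le5+c_1(4n^4)$. The group $G_0$ fixes every $\omega$ and is a subdirect product of normal subgroups of copies of $R$. This proves (1).

For $\omega,\omega'\in\Omega$ let $\beta$ be the sum of those terms of $\alpha$ whose group element takes $\omega$ to $\omega'$. Then $V_\omega\beta=0$. If $h$ is one of these group elements, then $\beta h^{-1}\in\F P_\omega$ annihilates $V_\omega$. By Lemma \ref{short} it annihilates $\F Y_\omega$, and so does $\beta$. Summing over $\omega'$ gives (2).
\end{proof}

Perturbing the arguments of a word inside a normal subgroup is a familiar device, used for example in \cite{hh,flp1}. The point of the next lemma is that it produces a single relation of lower degree, valid on every factor of a normal series.

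\begin{lem}\label{derive}
Let a finite group $G$ act faithfully on a finite set $Y$, and let $U$ be a normal $p$-subgroup of $G$. Then $G$ has normal subgroups $U=U_0>U_1>\dots>U_m=1$, with elementary abelian factors, such that the following holds. If $a\in\F_p\Gamma$ and $g\in G^d$ are such that $a(gy)$ annihilates $\F_pY$ for all $y\in U^d$, then each $(D_sa)(g)$ annihilates each $U_j/U_{j+1}$.
\end{lem}
\begin{proof}
By induction on $|U|$ it is enough to find $U_1$ when $U\ne1$. For each $U$-orbit $O$ choose a point $\xi_O\in O$, and let $U_O$ be the product of its stabilizer in $U$ and the Frattini subgroup $\Phi(U)$. This subgroup does not depend on the choice of the point, so $U_1=\bigcap_OU_O$ is normal in $G$. Some orbit is non-trivial, whence $U_1<U$. We write $U/\Phi(U)$ and its quotients additively.

Define a linear map $\theta_O:\F_pY\to U/U_O$ by sending $\xi_Ob$ to $bU_O$ for $b\in U$, and sending the points outside $O$ to zero. Put $v=\sum_O\xi_O$. For every $h\in G$ the vector $vh$ is a sum of points, exactly one from each $U$-orbit. Consequently
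\begin{equation}\label{affine}
\theta_O(vhb)=\theta_O(vh)+bU_O\qquad(h\in G,\ b\in U).
\end{equation}
Let $y=(y_1,\dots,y_d)\in U^d$. For $z\in\Gamma$ write $z(gy)=z(g)b_z$ with $b_z\in U$. Then $b_{zz'}=b_z^{z'(g)}b_{z'}$, and therefore $b_z\equiv\sum_sy_s\cdot(D_sz)(g)$ modulo $\Phi(U)$. If $a=\sum_za_zz$, then (\ref{affine}) gives
\[0=\theta_O\big(v\,a(gy)\big)-\theta_O\big(v\,a(g)\big)=\sum_za_zb_zU_O .\]
So $\sum_sy_s\cdot(D_sa)(g)$ lies in $U_O/\Phi(U)$ for every $O$. As $y$ is arbitrary, each $(D_sa)(g)$ annihilates $U/U_1$.
\end{proof}

\begin{prop}\label{modules}
For every non-zero $a\in\F_p\Gamma$ there is a number $f(a)$ with the following property. Let $K$ be a normal subgroup and $P$ a Sylow $p$-subgroup of a finite group $G$, and let $t\in P^d$. If a finite-dimensional $\F G$-module $V$ is annihilated by $a(g)$ for all $g\in t(P\cap K)^d$, then $\ell(K/C_K(V))\le f(a)$.
\end{prop}
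\begin{proof}
We use induction on $\deg a$. If $\deg a=0$, then $a(t)$ is invertible and $V=0$. Otherwise choose $s$ such that $a'=D_sa$ is non-zero and of smaller degree, and let $n$ be the number of terms of $a$.

In any quotient of $G$, the image of $P\cap K$ is the intersection of the images of $P$ and $K$. So we may factor out normal subgroups acting trivially on the module at hand. By (\ref{factors}), at the cost of adding $1$ to the bound, we may assume that $V$ is faithful and irreducible. By Proposition \ref{toperm}, at the further cost of $c_2(n)$, we may assume instead that $G$ acts faithfully on a set $Y$ and that all the $a(g)$ annihilate $\F_pY$. It remains to bound $\ell(K)$ in this situation.

Let $L$ be as in Lemma \ref{LC}. It is normal in $G$. Put $U=P\cap L$, $G_1=N_G(U)$ and $K_1=N_K(U)$. Then $P\le G_1$ and $U\le P\cap K=P\cap K_1$, and $K=LK_1$ by the Frattini argument. Apply Lemma \ref{derive} to $G_1$ and $U$. Each factor $W_j=U_j/U_{j+1}$ is a $G_1$-module annihilated by $a'(g)$ for all $g\in t(P\cap K_1)^d$. Extending scalars and using induction, we get $\ell(K_1/C_{K_1}(W_j))\le f(a')$. The quotient of $\bigcap_jC_{K_1}(W_j)$ by $C_K(U)$ is a $p$-group, so $\ell(K_1/C_K(U))\le f(a')+1$. Since $K/LC_K(U)$ is a quotient of $K_1/C_K(U)$, Lemma \ref{LC} yields $\ell(K)\le f(a')+7$. Thus we may take $f(a)=f(a')+c_2(n)+8$.
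\end{proof}

\begin{proof}[Proof of Theorem \ref{sylow}]
Apply Proposition \ref{modules} to $a=u-1$ and the regular module $\F G$. We obtain $\ell(K)\le f(u-1)$, and hence a series of length at most $3f(u-1)$.
\end{proof}

The following consequence extends Theorems 2 and 3 of Wilson \cite{wil}, where the Sylow $p$-subgroups are assumed to be periodic.

\begin{cor}\label{series}
If a Sylow $p$-subgroup $P$ of a profinite group $G$ satisfies a coset law, then $G$ has a finite characteristic series in which each factor is pro-$p$, pro-$p'$ or semisimple.
\end{cor}
\begin{proof}
The law holds on cosets of $P\cap K$ for some open normal subgroup $K$ of $G$. By Theorem \ref{sylow}, $\ell$ is bounded on the finite quotients of $G$. The series defining $\ell$ is compatible with epimorphisms, so we can pass to the inverse limit. An inverse limit of finite semisimple groups under epimorphisms is semisimple.
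\end{proof}

\section{Proof of the main theorem}

Fix a multilinear commutator word $w$ in $k$ variables. Let $\Z$ be the class of profinite groups in which every $\delta_k$-value has finite order. It is closed under subgroups and quotients, and it contains the groups of Theorem \ref{main}. By Baire's category theorem, every group in $\Z$ satisfies a coset law of the form $\delta_k^m=1$. So Corollary \ref{series} applies to it for every prime. Note that the set of $\delta_k$-values of a group is closed under conjugation and under taking commutators.

The next two lemmas adapt arguments of Shumyatsky \cite{s99,s00}.

\begin{lem}\label{virt}
Let $G\in\Z$, and let $D$ be an abstract subgroup generated by finitely many $\delta_k$-values of $G$. Then every virtually soluble quotient of $D$ is finite.
\end{lem}
\begin{proof}
The group $D/D'$ is finite, so $D'$ is finitely generated. It is generated by $\delta_k$-values of $G$, hence by finitely many of them. Repeating this, we see that all soluble quotients of $D$ are finite.

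If the lemma is false, then $D$ has an infinite quotient $Q$ with a torsion-free abelian normal subgroup $A$ of finite index. A $\delta_k$-value of $Q$ with an entry in $A$ belongs to $A$ and has finite order, so it is trivial. By Lemma \ref{cosets}(1), $\delta_k$ takes only finitely many values in $Q$. They form a normal set of elements of finite order, so $Q^{(k)}$ is finite by Dietzmann's lemma. But $Q/Q^{(k)}$ is finite too, a contradiction.
\end{proof}

We say that a profinite group has finite height if it has a finite normal series whose factors are pronilpotent or semisimple. By Ore's conjecture, proved in \cite{lost}, every element of a semisimple group is a $\delta_k$-value. Hence semisimple groups in $\Z$ are periodic, and so locally finite.

\begin{lem}\label{height}
If $G\in\Z$ has finite height, then any finitely many $\delta_k$-values generate a finite subgroup.
\end{lem}
\begin{proof}
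Suppose first that $G$ is pro-$p$, and let $Q$ be the closed subgroup generated by the given values. Let $\widehat L$ be the restricted Lie algebra associated with the $p$-dimension series of $Q$, and $L$ the ordinary Lie subalgebra generated by the classes of the generators in degree one. Then $L$ generates $\widehat L$ as a restricted algebra \cite[Chapters 11, 12]{ddms}. Since $Q$ satisfies a coset law, $L$ satisfies a polynomial identity \cite[Theorem 1]{wz}. Every Lie commutator in the generators is represented by a $\delta_k$-value, which has finite order. It is therefore killed by a power of the $p$-map, and in particular it is ad-nilpotent. By Zelmanov's theorem \cite[Theorem 1.1]{z17}, a finitely generated Lie algebra satisfying a polynomial identity is nilpotent if all commutators in the generators are ad-nilpotent. So $L$ is spanned by finitely many such commutators. Their iterated $p$th powers span $\widehat L$. Hence $\widehat L$ is finite, and so is $Q$.

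If $G$ is pronilpotent, the given values lie in a product of finitely many Sylow subgroups, and the result follows by projecting to each of them.

In general we use induction on the length of the series. Let $G_1$ be its largest proper term, and $D$ the abstract subgroup generated by the given values. By the cases already treated, $D_1=D\cap G_1$ has finite index in $D$. By Lemma \ref{virt}, the abstract subgroup $D_1^{(k)}$ also has finite index. It is thus generated by finitely many $\delta_k$-values of $G_1$, and is finite by induction.
\end{proof}

The following proof uses coprime centralizers in the manner of \cite[Proposition 9]{dms1}. Corollary \ref{series} and Lemma \ref{height} take the place of the periodicity of Sylow subgroups.

\begin{prop}\label{finheight}
Every group $G\in\Z$ has finite height.
\end{prop}
\begin{proof}
By Corollary \ref{series} for $p=2$ and the Feit--Thompson theorem, we may assume that $G$ is prosoluble. Let $\pi$ be a finite set of primes. Repeated use of Corollary \ref{series} shows that every prosoluble group in $\Z$ has a finite characteristic series in which each factor is pro-$\pi'$ or pro-$p$ for some $p\in\pi$. In particular, prosoluble pro-$\pi$ groups in $\Z$ have finite height.

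Let $S\in\Z$ be prosoluble with $ph(S)=\infty$. We claim that some subgroup of $S$ maps onto a product $A\times S_1$, where $A$ is finite, $A^{(k)}\neq1$, the orders of $A$ and $S_1$ are coprime, and $ph(S_1)=\infty$.

Some finite quotient of $S$ has derived length greater than $2k$, and it is covered by a Hall subgroup $S_0$ involving only finitely many primes. So $S_0$ has $\delta_k$-values $c_1,\dots,c_{2^k}$ with $\delta_k(c_1,\dots,c_{2^k})\ne1$. By Lemma \ref{height} they generate a finite subgroup $A$. Let $\pi$ be the set of prime divisors of $|A|$, and choose an open normal subgroup $H$ of $S$ with $H\cap A=1$. As $ph(H)=\infty$, the series of $H$ described above has a pro-$\pi'$ factor $M/R$ with $ph(M/R)=\infty$. By Proposition \ref{thompson}, the group $S_1=C/R=C_{M/R}(A)$ satisfies $ph(S_1)=\infty$. Since $AC/R\cong A\times S_1$, the claim is proved.

Suppose that $ph(G)=\infty$. Apply the claim to $G$, then to $S_1$, and so on, taking preimages at each step. We obtain subgroups $M_1\ge M_2\ge\cdots$ of $G$ and compatible epimorphisms $M_j\to A_1\times\dots\times A_j$, where the $A_i$ are finite groups of pairwise coprime orders with $A_i^{(k)}\ne1$. By compactness, $\bigcap_jM_j$ maps onto $\prod_iA_i$. This product contains a $\delta_k$-value all of whose coordinates are non-trivial. Such an element has infinite order, a contradiction.
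\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Proposition \ref{finheight} and Lemma \ref{height}, the abstract subgroup $D$ generated by all $\delta_k$-values is locally finite. The abstract group $G/D$ is soluble, so by Theorem \ref{known}(1) its $w$-values generate a locally finite subgroup. It remains to recall that local finiteness is preserved by extensions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Nikolov and Segal \cite{ns} proved that the terms of the abstract lower central series of a finitely generated profinite group are closed. This gives (a). For (b), apply Theorem \ref{main}(1) to the profinite completion, which also satisfies $w^e=1$.
\end{proof}

For part (2), let $\Y$ be the class of groups in $\Z$ in which $P^{(k)}$ is periodic for every Sylow subgroup $P$. It is closed under subgroups and quotients. Recall that a soluble periodic profinite group has finite exponent.

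\begin{lem}\label{central}
If $B\in\Y$ and $B/Z_c(B)$ is periodic, then $B^{(c)}$ is periodic.
\end{lem}
\begin{proof}
Let $c=1$ and $Z=Z(B)$. It is enough to show that the abelian group $B'\cap Z$ is periodic. For a Sylow $p$-subgroup $P$ of $B$, the transfer in finite quotients gives $P\cap B'\cap Z\le P'$. By Herfort's theorem \cite{he}, only finitely many primes divide the order of $B/Z$, and for all other primes $P'=1$. Further, the central quotient of $P/P^{(k)}$ is soluble and periodic, so it has finite exponent. Mann \cite{mann} showed that the exponent of the derived subgroup of a finite group is bounded in terms of that of the central quotient. Hence $P'/P^{(k)}$ has finite exponent and $P'$ is periodic. So $B'\cap Z$ is a product of finitely many periodic Sylow subgroups.

If $c>1$, apply this case to $B/Z_{c-1}(B)$. We find that $B'/Z_{c-1}(B')$ is periodic, and induction completes the proof.
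\end{proof}

Call a profinite group good if $H^{(j)}$ is periodic for some open normal subgroup $H$ and some $j$. Clearly, if $T$ is a periodic normal subgroup and $G/T$ is good, then $G$ is good.

\begin{lem}\label{abelian}
Let $N$ be an abelian normal subgroup of $G\in\Y$. If $G/N$ is good, then so is $G$.
\end{lem}
\begin{proof}
For fixed $g_2,\dots,g_{2^k}\in G$, the map
\[n\mapsto\delta_k(n,g_2,\dots,g_{2^k})=[n,g_2,\delta_1(g_3,g_4),\dots,\delta_{k-1}(g_{2^{k-1}+1},\dots,g_{2^k})]\]
is a continuous endomorphism of $N$. Its image is periodic, and so has finite exponent. By Baire's theorem there are an integer $m\ge1$, an open normal subgroup $H$ and cosets $t_iH$ such that this exponent divides $m$ whenever $g_i\in t_iH$ for all $i$. We may factor out the periodic subgroup $\{n\in N\mid n^m=1\}$. Then $\delta_k$ vanishes on $N\times t_2H\times\dots\times t_{2^k}H$. By Lemma \ref{cosets}(2) it vanishes on $N\times H\times\dots\times H$, whence
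\[[N,H,H',\dots,H^{(k-1)}]=1.\]
Since $G/N$ is good, we can shrink $H$ and choose $j\ge k$ so that $B=H^{(j)}$ is periodic modulo $N$. Now $B\cap N\le Z_k(B)$, and Lemma \ref{central} shows that $H^{(j+k)}$ is periodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Since $P^{(k)}\le w(P)$, we have $G\in\Y$. We show that every group $G\in\Y$ is good, by induction on the length of the series provided by Proposition \ref{finheight}. Let $N$ be its last non-trivial term, so that $G/N$ is good.

If $N$ is semisimple, then it is periodic and we are done. If $N$ is pronilpotent, then $N^{(k)}$ is the Cartesian product of the periodic groups $N_p^{(k)}$, where $N_p$ runs over the Sylow subgroups of $N$. Only finitely many of these are non-trivial, for otherwise $N$ would have a $\delta_k$-value of infinite order. So $N^{(k)}$ is periodic. Applying Lemma \ref{abelian} along the derived series of $N$, we see that $G/N^{(k)}$ is good. Hence $G$ is good.

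Thus $G$ has a periodic normal subgroup with virtually soluble quotient. By Theorem \ref{known}(2), $w(G)$ is periodic, and so it is locally finite by the Wilson--Zelmanov theorem.
\end{proof}

We conclude by showing that Theorem \ref{main} cannot be extended to all words. The way of prescribing the values of a word on generating pairs of a simple group is well known; compare \cite{ab}.

\begin{ex}\label{example}
Let $\Gamma$ be free of rank $2$, and let $R$ be the intersection of the kernels of all epimorphisms $\Gamma\to A_5$. Then $\Gamma/R$ is the direct product of the corresponding copies of $A_5$. This group is perfect, so there is $u\in\Gamma^{(4)}$ whose image has order $2$ in every coordinate. In other words, $u$ takes every generating pair of $A_5$ to an involution. Put $w=u^2$.

Let $H=SL_2(5)$, with central involution $z$, and let $V=\mathbb Z_3[H](1-z)$, where $\mathbb Z_3$ is the ring of $3$-adic integers. Then $V$ is a non-zero free $\mathbb Z_3$-module of finite rank, inverted by $z$. Set $G=V\rtimes H$, so that $G/V\langle z\rangle\cong A_5$.

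Let $g_1,g_2\in G$. If their images generate a proper subgroup of $A_5$, that subgroup is metabelian. Then $\langle g_1,g_2\rangle$ has derived length at most $4$ and $w(g_1,g_2)=1$. Otherwise the image of $u(g_1,g_2)$ in $H$ has order $4$, and $w(g_1,g_2)\in Vz$. The coset $Vz$ is a single conjugacy class of involutions. So the set of $w$-values is $\{1\}\cup Vz$, and $G$ satisfies the law $w^2=1$.

Two distinct elements of $Vz$ generate an infinite abstract dihedral group. Its closure $\mathbb Z_3\rtimes C_2$ is not pronilpotent. Therefore every pronilpotent subgroup generated by $w$-values has order at most $2$, although $w(G)=V\langle z\rangle$ is not periodic and two $w$-values can generate an infinite subgroup.
\end{ex}

\end{document}
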